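# The product formula for the Dunkl kernel and the $L^p$-boundedness of Dunkl translations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite reflection group and every nonnegative multiplicity, we prove that the Dunkl kernel satisfies a product formula with signed measures of uniformly bounded total variation. Hence Dunkl translations are uniformly bounded on $L^p$ for all $1\le p\le\infty$, and Young's inequality holds for the Dunkl convolution. A key step is that, for Weyl groups, these measures are supported in the classical Horn polytopes, whatever the multiplicity. We also show that the corresponding product formula can fail for Jacobi polynomials of type $BC_2$.

## 1. Introduction

Van Horssen and van Pruijssen [HP1] study the non-symmetric Jacobi polynomials of type $BC_1$ as vector-valued functions. They construct operators that shift the multiplicity, and for geometric multiplicities they compare the theory with that of spherical functions. Such shift operators now exist for all root systems, by work of Opdam and Toledano Laredo and by [HP2].

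Behind this work lies a basic question of the subject: how much of the harmonic analysis of spherical functions survives for non-symmetric eigenfunctions and arbitrary multiplicities? The defining property of spherical functions is their product formula, and its analogue has been missing even in the rational theory. We prove it there in full generality.

### The problem

Let $V$ be a Euclidean space of dimension $n$. Let $R\subset V$ be a reduced root system, not necessarily crystallographic or spanning, with reflection group $W$. Normalize $|\alpha|^2=2$ and write $\alpha(x)=\langle\alpha,x\rangle$. Let $k:R\to[0,\infty)$ be $W$-invariant. Roots of multiplicity zero can be deleted, so we assume $k>0$.

The Dunkl operators are
$$T_\eta f=\partial_\eta f+\sum_{\alpha\in R_+}k_\alpha\,\alpha(\eta)\,\frac{f-f\circ s_\alpha}{\alpha}.$$
The Dunkl kernel $e(x,\xi)=E_k(x,i\xi)$ is determined by $T_\eta e(x,\cdot)=i\langle x,\eta\rangle e(x,\cdot)$ and $e(x,0)=1$. Put $dm=c\prod_{\alpha\in R_+}|\alpha(x)|^{2k_\alpha}dx$, with $\int e^{-|x|^2/2}dm=1$. The Dunkl transform, translation and convolution are defined by
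$$\mathcal Ff(\xi)=\int f(x)e(-x,\xi)\,dm(x),\qquad \mathcal F(\tau_xf)=e(x,\cdot)\mathcal Ff,\qquad \mathcal F(f*g)=\mathcal Ff\,\mathcal Fg .$$
Let $\nu_{x,y}$ be the distribution $f\mapsto\tau_xf(y)$.

The conjecture that $\nu_{x,y}$ is a measure goes back to Rösler [R2]; see [AAS]. The closely related question of whether $\tau_x$ is bounded on $L^p(m)$ for $p\neq2$ is stated as open in [DH2] and, as recently as October 2026, in [X].

### Previous results

- For $W=\mathbb Z_2^n$, both questions have a positive answer by explicit formulas (Rösler [R1], Thangavelu–Xu [TX], Amri–Anker–Sifi [AAS]).
- For general $W$, translations are $L^p$-bounded on *radial* functions (Rösler [R4], [TX], Gorbachev–Ivanov–Tikhonov [GIT]).
- Dziubański and Hejna [DH1, DH2] estimated translates of sufficiently smooth and decaying functions. They also showed that translations do not preserve positivity when $R\ne\emptyset$.
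- The support of $\nu_{x,y}$ satisfies the triangle inequalities and, for Weyl groups, their dominance-order versions (Trimèche [T], [AAS]).
- For the $W$-averaged kernel, positive product formulas hold in the geometric cases and for three continuous series of type $B$ [R5].

### Results

**Theorem A.** *There is a constant $A=A(R,k)$ such that every $\nu_{x,y}$ is a compactly supported real measure of total variation at most $A$, and*
$$e(x,\xi)\,e(y,\xi)=\int_Ve(z,\xi)\,d\nu_{x,y}(z).$$
*Consequently, for all $x\in V$ and $1\le p,q,r\le\infty$ with $\frac1p+\frac1q=1+\frac1r$,*
$$\|\tau_x\|_{L^p(m)\to L^p(m)}\le A^{|1-2/p|},\qquad \|f*g\|_r\le A\|f\|_p\|g\|_q .$$

If $W$ is a Weyl group, we identify $V$ with the Lie algebra of a maximal torus of a compact connected group $G$ with Weyl group $W$. We extend the inner product invariantly to $\mathfrak g$. The *Horn set* is
$$H(x,y)=V\cap(G\cdot x+G\cdot y),$$
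where $G$ acts by the adjoint action. It is the $W$-orbit of the Horn polytope.

**Theorem B.** *Let $z\in\operatorname{supp}\nu_{x,y}$.*

*(a) For every finite $W$-invariant set $O\subset V$ and all $a,b\in\mathbb R$,*
$$\#\{\mu\in O:\langle\mu,z\rangle>a+b\}\le\#\{\mu\in O:\langle\mu,x\rangle>a\}+\#\{\mu\in O:\langle\mu,y\rangle>b\}.$$

*(b) If $W$ is a Weyl group, then $z\in H(x,y)$.*

**Theorem C.** *Let $R$ be irreducible and span $V$, and let $x,y\ne0$. Then $\nu_{x,y}$ is absolutely continuous, unless $W$ is a Weyl group and $H(x,y)$ has empty interior.*

In type $A$, averaging over $W$ shows that the $\beta$-sum of two spectra [GM] is, for every $\beta>0$, a finite signed measure on the Horn polytope. We do not settle the separate conjecture [R4] that the averaged measures are positive.

Section 6 also gives a decay estimate for $e(x,\xi)$ that is uniform in both variables. Section 7 contains the $BC_2$ counterexample.

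### Method

Near a frequency $\xi_0\neq0$ we set the multiplicity to zero on all roots that do not vanish at $\xi_0$. This turns convolution for $R$ into convolution for a subsystem of smaller rank, with a polynomial weight. Theorem B(a) makes that weight submultiplicative. Theorem B is proved in turn by analytic continuation, using the same reduction. Finally, the dyadic frequency scales can be summed because a scale that fails to decay forces the Horn set to be thin.

## 2. Preliminaries

Put $\gamma=\sum_{\alpha\in R_+}k_\alpha$, $D=n+2\gamma$ and $d(x,y)=\min_{w\in W}|wx-y|$. For $I\subset R$ put
$$P_I(x)=\prod_{\alpha\in I\cap R_+}(1+|\alpha(x)|)^{k_\alpha}.$$
The function $P_R$ is $W$-invariant, and
$$P_R(x)\le C(1+d(x,y))^\gamma P_R(y).\tag{1}$$

We use four published facts.

**(F1)** [dJ, R3] The kernel $e$ is entire. It satisfies $e(x,\xi)=e(\xi,x)=e(wx,w\xi)$ and $e(sx,\xi)=e(x,s\xi)$ for $s\in\mathbb C$. For real arguments, $\overline{e(x,\xi)}=e(-x,\xi)$. For real $x$, we have $|\partial_\xi^\beta e(x,\xi)|\le|x|^{|\beta|}\exp(|x||\operatorname{Im}\xi|)$.

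**(F2)** [dJ] The operators $T_\eta$ are skew-symmetric for $m$. The transform $\mathcal F$ is an automorphism of Schwartz space and is unitary on $L^2(m)$, with $\mathcal F^{-1}f(x)=\mathcal Ff(-x)$.

**(F3)** [AAS, Theorem 5.1] If $z\in\operatorname{supp}\nu_{x,y}$, then each of $|x|,|y|,|z|$ is at most the sum of the other two.

**(F4)** [DH2, Lemma 3.1] $\int_{|\xi|\le r}|e(x,\xi)|^2dm(\xi)\le C_rP_R(x)^{-2}$.

For Schwartz functions $f$,
$$\langle\nu_{x,y},f\rangle=\int e(x,\xi)e(y,\xi)\mathcal Ff(\xi)\,dm(\xi).\tag{2}$$
This is continuous in $(x,y)$, and it is real if $f$ is real. By (F2) and (F3), $\langle\nu_{x,y},e(\cdot,\xi)\rangle=e(x,\xi)e(y,\xi)$. So the first assertion of Theorem A amounts to
$$|\langle\nu_{x,y},f\rangle|\le A\|f\|_\infty.\tag{3}$$

If $R=\emptyset$, then $\nu_{x,y}=\delta_{x+y}$. Under an orthogonal decomposition of $(V,R)$, both $e$ and $\nu_{x,y}$ are tensor products.

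A subsystem $J\subset R$ is *parabolic* if $J=\{\alpha:\alpha(\xi_0)=0\}$ for some $\xi_0\in V$. We regard $J$ as a root system in the same space $V$, with multiplicity $k|_J$. We write $W_J,T^J_\eta,e_J,m_J,\nu^J_{x,y}$ for the associated objects. The open set
$$\Omega_J=\{\xi:\alpha(\xi)\ne0\text{ for all }\alpha\in R\setminus J\}$$
is $W_J$-invariant. On it, $dm/dm_J$ is positive and real analytic.

**We prove (3) and Theorem B together by induction on the rank of $R$.** Both are clear in rank zero. From §3.3 to the end of §5, we assume both for all root systems of smaller rank. These include the proper parabolic subsystems of $R$.

## 3. Transplantation to a parabolic subsystem

### 3.1. Cutoffs

For an integer $N\geq 0$ and $B\ge1$, put
$$\|\chi\|_{N,B}=\max_{0\le l\le N}B^{-l}\sup_\xi\|\nabla^l\chi(\xi)\|,$$
where $\nabla^l\chi$ is normed as a multilinear form. We need four properties.

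1. $\|\chi\chi'\|_{N,2B}\le\|\chi\|_{N,B}\|\chi'\|_{N,B}$, by Leibniz's rule.

2. Let $g$ be real analytic near a compact set $Q$, so that $\|\nabla^lg\|\le C^{l+1}l!$ on $Q$. If $\operatorname{supp}\chi\subset Q$ and $B\ge2CN$, then Leibniz's rule gives $\|g\chi\|_{N,B}\le2C\|\chi\|_{N,B}$.

3. For $|\eta|=1$, both $\partial_\eta\chi$ and $(\chi-\chi\circ s_\alpha)/\alpha$ have $\|\cdot\|_{N,B}$-norm at most $\sqrt2B\|\chi\|_{N+1,B}$. Indeed, the second function equals $\int_0^1\partial_\alpha\chi(\xi-t\alpha(\xi)\alpha)\,dt$, and the linear maps in the integrand are contractions.

4. Fix a smooth $\theta\ge0$ of integral one supported in $\{|\xi|\le r\}$. For $N\geq1$, let $\theta_N$ be the $N$-fold convolution power of $N^n\theta(N\cdot)$. It is supported in the same ball. For every Borel set $E$ we have $\|1_E*\theta_N\|_{N,CN}\le1$, with $C$ depending only on $\theta$. To see this, put each derivative on a different factor.

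The functions in property 4 are Ehrenpreis's cutoffs; see [Hö, §§1.4, 8.4].

### 3.2. The transplantation kernel

Let $J$ be parabolic, with $J=R$ allowed. For $\chi\in C_c^\infty(\Omega_J)$ define
$$L_\chi(x,y)=\int\chi(\xi)\,e(x,\xi)\,e_J(-y,\xi)\,dm_J(\xi).$$
By the inversion formula for $J$,
$$\chi(\xi)e(x,\xi)=\int L_\chi(x,y)\,e_J(y,\xi)\,dm_J(y).\tag{4}$$

**Proposition 1.** *For each compact $Q\subset\Omega_J$ there is $C\ge1$ such that, if $\operatorname{supp}\chi\subset Q$, $N\ge1$ and $B\ge CN$, then*
$$|L_\chi(x,y)|\le\frac{C\,\|\chi\|_{N,B}}{P_R(x)P_J(y)}\,\min\Big(1,\frac{CB}{d(x,y)}\Big)^N.$$

As in [HP1], we treat the non-symmetric eigenfunction as a vector, here $(e(wx,\cdot))_{w\in W}$, that solves a first-order system. Parabolic forms of this system are used by Langen [L]. For $J=R$, the integration by parts below is that of [DH2, §3].

*Proof.* Enlarge $Q$ so that it is $W_J$-invariant. On $Q$ we have $dm_J\le C\,dm$. Cauchy–Schwarz and (F4), applied to $R$ and to $J$, give
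$$|L_\chi(x,y)|\le C\|\chi\|_\infty P_R(x)^{-1}P_J(y)^{-1}.\tag{5}$$

Let $|\eta|=1$. Put $\chi_\alpha=(\chi-\chi\circ s_\alpha)/\alpha$ for $\alpha\in J$, and $\chi_\alpha=\chi/\alpha$ for $\alpha\notin J$. Put also
$$\chi_0=\partial_\eta\chi-\sum_{\alpha\in R_+\setminus J}k_\alpha\alpha(\eta)\chi_\alpha.$$
All these functions are supported in $Q$. The eigenvalue equation and the identity $e(x,s_\alpha\xi)=e(s_\alpha x,\xi)$ give
$$T^J_\eta\big(\chi e(x,\cdot)\big)=\big(i\langle x,\eta\rangle\chi+\chi_0\big)e(x,\cdot)+\sum_{\alpha\in R_+}k_\alpha\alpha(\eta)\chi_\alpha\,e(s_\alpha x,\cdot).$$
Integrate against $e_J(-y,\cdot)\,dm_J$ and use skew-symmetry:
$$i\langle y-x,\eta\rangle L_\chi(x,y)=L_{\chi_0}(x,y)+\sum_{\alpha\in R_+}k_\alpha\alpha(\eta)L_{\chi_\alpha}(s_\alpha x,y).\tag{6}$$

Fix $x,y$ with $d(x,y)>0$. Let $a_l$ be the supremum of $|L_\chi(wx,y)|$ over $w\in W$ and over $\chi$ supported in $Q$ with $\|\chi\|_{l,B}\le1$. Apply (6) at $(wx,y)$, with $\eta$ parallel to $y-wx$. Properties 2 and 3 give
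$$a_{l+1}\le \frac{CB}{d(x,y)}\,a_l\qquad(l<N).$$
Together with (5), this proves the proposition. ∎

Now let $\chi$ range over a bounded subset of $C_c^\infty(\Omega_J)$. Combine Proposition 1 with (1), $dm_J\le CP_J^2\,dx$ and $dm\le CP_R^2\,dx$. For every $N$ we obtain
$$|L_\chi(x,x')|\,dm_J(x')\le C_N\frac{(1+d(x,x'))^{-N}}{P_{R\setminus J}(x')}\,dx',\tag{7}$$
$$|L_\chi(-z,-z')|\,dm(z)\le C_N(1+d(z,z'))^{-N}P_{R\setminus J}(z')\,dz.\tag{8}$$

### 3.3. Triple products

Assume that $R$ spans $V$. For $\psi\in C_c^\infty(V)$ put
$$K_\psi(x,y,z)=\int\psi(\xi)\,e(x,\xi)e(y,\xi)e(-z,\xi)\,dm(\xi).$$

The sets $\Omega_J$, with $J$ a proper parabolic subsystem, cover $V\setminus\{0\}$. We can therefore fix $r\in(0,\frac14)$ and a finite Borel partition $(E_i)$ of $\{\frac14\le|\xi|\le3\}$ such that the closed $3r$-neighbourhood of $E_i$ lies in some $\Omega_{J_i}$ with $J_i$ proper. Let $E_i'$ be the closed $2r$-neighbourhood of $E_i$.

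Suppose $\psi$ is supported in the annulus $\mathbb A=\{\frac12\le|\xi|\le2\}$. For any $N\ge1$ put
$$\chi_i=1_{E_i'}*\theta_N,\qquad\chi_i'=\psi\cdot(1_{E_i}*\theta_N)\cdot\frac{dm}{dm_{J_i}}.$$
Then $\psi\,dm=\sum_i\chi_i^2\chi_i'\,dm_{J_i}$. Apply (4) to $\chi_ie(x,\cdot)$ and to $\chi_ie(y,\cdot)$, and then use the product formula for $J_i$. This gives
$$K_\psi(x,y,z)=\sum_i\iiint L_{\chi_i}(x,x')L_{\chi_i}(y,y')L_{\chi_i'}(-z,-z')\,d\nu^{J_i}_{x',y'}(z')\,dm_{J_i}(x')\,dm_{J_i}(y').\tag{9}$$
The kernels in the $i$-th term are those for $J_i$. The integrals converge absolutely because, by induction, the measures $\nu^{J_i}_{x',y'}$ are uniformly bounded. These measures depend weakly continuously on $(x',y')$, so they and their total variations form measurable families.

## 4. The support

The next proposition shows that $R$ inherits a large class of inequalities from its proper parabolic subsystems.

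**Proposition 2.** *Let $R$ span $V$. Let $\varphi_1,\varphi_2,\varphi_3:V\to\mathbb R$ be continuous, $W$-invariant and positively homogeneous of degree one. Suppose that*
$$\varphi_1(x)+\varphi_2(y)+\varphi_3(z)\ge0\tag{10}$$
*whenever $z\in\operatorname{supp}\nu^J_{x,y}$ for a proper parabolic $J$. Then (10) holds whenever $z\in\operatorname{supp}\nu_{x,y}$.*

*Proof.* Let $\Gamma\subset V^3$ be the set where (10) fails. It is an open $W^3$-invariant cone. We show that on $\Gamma$ the distribution $\nu_{x,y}$ has a density that is analytic under dilation of each variable separately. We then show that this density vanishes.

**Step 1: exponentially small dyadic pieces.** Let $U$ be open with compact closure in $\Gamma$. Choose $\delta>0$ such that $(x',y',z')\in\Gamma$ whenever $(x,y,z)\in U$ and all of $d(x,x')$, $d(y,y')$, $d(z,z')$ are less than $\delta$.

Let $\varepsilon>0$, to be fixed below, and put $N_j=\lceil\varepsilon2^j\rceil$. Define
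$$\zeta_j=1_{\{|\xi|\le3/2\}}*\theta_{N_{j+1}},\qquad\psi_j(\xi)=\zeta_j(\xi)-\zeta_{j-1}(2\xi)\quad(j\ge1).$$
Each $\psi_j$ is supported in $\mathbb A$, and
$$\zeta_0(\xi)+\sum_{j=1}^l\psi_j(2^{-j}\xi)=\zeta_l(2^{-l}\xi)\to1$$
boundedly as $l\to\infty$. Put $K_0=K_{\zeta_0}$. For $j\geq1$ and $\lambda=2^j$, put
$$K_j(x,y,z)=\lambda^DK_{\psi_j}(\lambda x,\lambda y,\lambda z).$$
By (2) and dominated convergence, as distributions in $z$,
$$\nu_{x,y}=\sum_{j\ge0}K_j(x,y,z)\,dm(z).\tag{11}$$

Use (9) for $\psi_j$ with $N=N_j$. Since $N_j\le N_{j+1}\le2N_j$, properties 1, 2 and 4 show that $\chi_i$ and $\chi_i'$ have $\|\cdot\|_{N,CN}$-norm at most $C$. Their supports lie in fixed compact sets. By Proposition 1, each of the three kernels in (9) is bounded by $C\beta(d)^N$, where $d$ is the orbit distance between its arguments and
$$\beta(t)=\min(1,C_1N/t).$$
The constants $C$ and $C_1$ do not depend on $j$ or $\varepsilon$.

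Take $\varepsilon=\delta/(4C_1)$. For large $j$ we have $N\le2\varepsilon\lambda$, so $\beta(t)\le\frac12$ for $t\ge\delta\lambda$.

Let $(x,y,z)\in U$, and evaluate (9) at $(\lambda x,\lambda y,\lambda z)$. By hypothesis, the integration involves only triples $(x',y',z')\notin\Gamma$. Hence at least one of the three distances is at least $\delta\lambda$. Fix an integer $\ell>D$. For large $j$, the product of the three kernels is at most
$$C\,2^{\ell-N}\beta(d(\lambda x,x'))^\ell\beta(d(\lambda y,y'))^\ell\le C'\,2^{-N}(1+|x'|/\lambda)^{-\ell}(1+|y'|/\lambda)^{-\ell}.$$
Integrating, and using the uniform bound on the measures $\nu^{J_i}_{x',y'}$, we find $c>0$ with
$$|K_j|\le C\lambda^{3D}2^{-\varepsilon\lambda}\le C'\exp(-c\lambda)\quad\text{on }U.\tag{12}$$

Thus $K=\sum_jK_j$ is continuous on $U$. By (11), $\nu_{x,y}$ equals $K(x,y,z)\,dm(z)$ on $\{z:(x,y,z)\in U\}$. This property determines $K$ independently of the cutoffs. So $K$ is a well-defined continuous function on all of $\Gamma$.

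**Step 2: analyticity.** Let $s_0$ be real with $(s_0x,y,z)\in U$. By (F1), the function $f_j(s)=K_j(sx,y,z)$ is entire, and
$$|f_j(s)|\le C\lambda^D\exp(2\lambda|x||\operatorname{Im}s|).$$
By (12), $\log|f_j|\le C-c\lambda$ on a real interval centred at $s_0$. On the disc with this interval as diameter, $\log|f_j|\le C\lambda$.

Apply the two-constants theorem in the upper and lower half-discs. The harmonic measure of the circular arc tends to zero at $s_0$. Hence $\log|f_j|\le C-c\lambda/2$ on a smaller disc independent of $j$, and $\sum_jf_j$ converges uniformly there.

It follows that $s\mapsto K(sx,y,z)$ is real analytic on $\{s:(sx,y,z)\in\Gamma\}$. The same argument applies to dilations of $y$ and of $z$.

**Step 3: continuation.** Let $(x,y,z)\in\Gamma$. One of the three terms in (10) is negative. Suppose it is $\varphi_1(x)$; the other cases are identical. Then $x\ne0$, and $(sx,y,z)\in\Gamma$ for all $s\ge1$.

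By (F3), $K(sx,y,z)=0$ for large $s$. By Step 2, $K(x,y,z)=0$. So $K$ vanishes on $\Gamma$, which proves the proposition. ∎

**Proof of Theorem B for $R$.**

(a) Both sides are additive in $O$, so we may assume that $O$ is a single orbit. All its elements then have the same component in $R^\perp$. Moreover, $z$ and $x+y$ have the same component in $R^\perp$. Absorbing these contributions into $a$ and $b$, we may assume that $R$ spans $V$.

Let $o_1(v)\ge\dots\ge o_{|O|}(v)$ be the numbers $\langle\mu,v\rangle$, $\mu\in O$, in decreasing order. The inequality in (a) holds for all $a,b$ if and only if
$$o_i(x)+o_j(y)-o_{i+j-1}(z)\ge0\qquad\text{whenever }i+j-1\le|O|.$$
The functions $o_i$ are continuous, $W$-invariant and positively homogeneous. Since $O$ is $W_J$-invariant, these inequalities hold for every proper parabolic $J$ by induction. Proposition 2 gives them for $R$.

(b) Splitting off the centre of $\mathfrak g$, we may assume that $R$ spans $V$. For $J=\{\alpha:\alpha(\xi_0)=0\}$, let $G_J$ be the centralizer of $\xi_0$. It is connected and has Weyl group $W_J$. Put
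$$H_J(x,y)=V\cap(G_J\cdot x+G_J\cdot y)\subset H(x,y).$$
By induction, $\operatorname{supp}\nu^J_{x,y}\subset H_J(x,y)$ for proper $J$.

Write $v^+$ for the dominant element of $Wv$. The dominant triples $(x,y,z)$ with $z\in H(x,y)$ form a closed convex cone [BS, KLM]. So the condition $z\in H(x,y)$ is equivalent to a family of inequalities
$$\langle a_1,x^+\rangle+\langle a_2,y^+\rangle+\langle a_3,z^+\rangle\ge0.$$
Apply Proposition 2 to each of them. ∎

## 5. The uniform bound

By the tensor product property, we may assume that $R$ is irreducible and spans $V$.

### 5.1. The weight is submultiplicative

For a proper parabolic $J$ and $t\ge0$, put
$$q_t(x)=\#\{\alpha\in R_+\setminus J:|\alpha(x)|>t\},\qquad\Lambda_J(x,y,z)=\frac{P_{R\setminus J}(z)}{P_{R\setminus J}(x)P_{R\setminus J}(y)}.$$
The dependence of $q_t$ on $J$ is understood. Let $\kappa=\min_\alpha k_\alpha>0$.

**Lemma 3.** *Let $z\in\operatorname{supp}\nu^J_{x,y}$. Then $\Delta_t:=q_t(x)+q_t(y)-q_{2t}(z)\ge0$ for all $t>0$, and*
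$$\Lambda_J(x,y,z)\le C\exp\Big(-\kappa\int_1^\infty\Delta_t\,\frac{dt}t\Big)\le C.$$

*Proof.* For each value $c$ of $k$, the set $O_c=\{\alpha\in R\setminus J:k_\alpha=c\}$ is invariant under $W_J$ and under $-1$. Apply Theorem B(a) for $J$ to $O_c$, with $a=b=t$. It shows that the contribution $\Delta_t^c$ of $O_c$ to $\Delta_t$ is nonnegative.

The function $\log(1+|u|)$ differs by a bounded amount from $\int_1^\infty1_{\{|u|>t\}}\,dt/t$, and also from $\int_1^\infty1_{\{|u|>2t\}}\,dt/t$. Therefore
$$\log\Lambda_J=-\sum_cc\int_1^\infty\Delta^c_t\,\frac{dt}t+O(1),$$
and the lemma follows. ∎

### 5.2. The case of equality

If $W$ is a Weyl group, define $H_J$ as in §4. Otherwise put $H_J(x,y)=V$. In both cases the following hold for every parabolic $J$, including $J=R$.

**(H1)** $\operatorname{supp}\nu^J_{x,y}\subset H_J(x,y)$.

**(H2)** Every point of $H_J(x,y)$ is within $|x-x'|+|y-y'|$ of a point of $H_J(x',y')$.

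For (H2), compare $g\cdot x+h\cdot y$ with $g\cdot x'+h\cdot y'$. Then use the standard fact that the map sending an element of $\mathfrak g_J$ to its dominant conjugate is 1-Lipschitz, together with the $W_J$-invariance of $H_J(x',y')$.

Call a pair $(x,y)$ of nonzero vectors *critical* if there are a proper parabolic $J$, elements $u,v\in W$ and a point $z\in H_J(ux,vy)$ such that
$$q_0(z)\ge q_0(ux)+q_0(vy).\tag{13}$$
A pair of regular vectors is not critical, because the right side is then $2|R_+\setminus J|$.

**Lemma 4.** *If $(x,y)$ is critical, then $W$ is a Weyl group and $H_R(x,y)$ lies in a union of at most $|W|$ affine hyperplanes.*

*Proof.* Let $J_1$ and $J_2$ be the sets of roots vanishing at $ux$ and at $vy$. Both are proper parabolic. Since $q_0(z)\le|R_+\setminus J|$, inequality (13) implies
$$|R|\le|J|+|J_1\setminus J|+|J_2\setminus J|.\tag{14}$$
The irreducible groups that are not Weyl groups have the following root counts.

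| Type | Positive roots | Most positive roots in a proper parabolic subsystem |
|---|---|---|
| $I_2(l)$, $l=5$ or $l\ge7$ | $l$ | 1 |
| $H_3$ | 15 | 5 |
| $H_4$ | 60 | 15 |

So among these, (14) could hold only for $H_3$, with $J$ and $J_1$ disjoint and both of type $I_2(5)$. This is impossible, because any two fivefold axes of the icosahedron lie in a common mirror. Hence $W$ is a Weyl group.

Write $z=X+Y$ with $X\in G_J\cdot ux$ and $Y\in G_J\cdot vy$. Let $\mathfrak m=\mathfrak g_J^\perp$. The operators $\operatorname{ad}X$, $\operatorname{ad}Y$ and $\operatorname{ad}z$ preserve $\mathfrak m$. Their ranks there are $2q_0(ux)$, $2q_0(vy)$ and $2q_0(z)$. The linear map
$$\mathfrak m\to[\mathfrak m,X]\times[\mathfrak m,Y],\qquad Z\mapsto([Z,X],[Z,Y]),$$
has rank at least $2q_0(z)$, since the sum of its components is $[Z,z]$. By (13) it is surjective. Consequently the map
$$G\times(G_J\cdot X)\times(G_J\cdot Y)\to(G\cdot x)\times(G\cdot y),\qquad(g,X',Y')\mapsto(g\cdot X',g\cdot Y'),\tag{15}$$
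is a submersion at $(1,X,Y)$. Its image therefore has nonempty interior.

Let $\xi_0\ne0$ define $J$, and put $c=\langle\xi_0,z\rangle$. By Chevalley's restriction theorem, the polynomial
$$p=\prod_{w\in W}\big(\langle w\xi_0,\cdot\rangle-c\big)$$
extends from $V$ to a $G$-invariant polynomial $\tilde p$ on $\mathfrak g$.

Since $G_J$ fixes $\xi_0$, every element of $G_J\cdot X+G_J\cdot Y$ is $G_J$-conjugate to some $z'\in V$ with $\langle\xi_0,z'\rangle=c$. So the analytic function $(X',Y')\mapsto\tilde p(X'+Y')$ vanishes on the image of (15). It then vanishes on the whole connected manifold $(G\cdot x)\times(G\cdot y)$. Thus $p=0$ on $H_R(x,y)$. ∎

### 5.3. One frequency scale

Fix a smooth $\zeta$ with $\zeta=1$ on $\{|\xi|\le1\}$ and $\zeta=0$ on $\{|\xi|\ge2\}$. Put $\psi(\xi)=\zeta(\xi)-\zeta(2\xi)$, and define the measure
$$d\sigma_{x,y}(z)=K_\psi(x,y,z)\,dm(z).$$
Use (9) with fixed cutoffs, and apply (7) and (8). For every Borel set $S$ we get
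$$|\sigma_{x,y}|(S)\le C\sum_{J}\iiint\frac{I_S(z')\,\Lambda_J(x',y',z')\;d|\nu^J_{x',y'}|(z')\,dx'\,dy'}{(1+d(x,x'))^{n+1}(1+d(y,y'))^{n+1}}.\tag{16}$$
Here $J$ runs over the proper parabolic subsystems, and
$$I_S(z')=\int_S(1+d(z,z'))^{-n-1}dz\le C.$$
By Lemma 3 and the induction hypothesis, $\|\sigma_{x,y}\|\le C$ uniformly in $x$ and $y$. To sum over scales we need the following improvement. Put $\vartheta=\frac12\min(1,\kappa)$.

**Proposition 5.** *Let $|x|,|y|\ge1$ and $M\ge1$. Suppose that none of the numbers $|\alpha(x)|,|\alpha(y)|$, $\alpha\in R$, lies in $(M^{-1},M)$. Then*
$$|\sigma_{x,y}|(H_R(x,y))\le CM^{-\vartheta}.$$
*If in addition $(x,y)$ is not critical and none of these numbers lies in $(0,M)$, then $\|\sigma_{x,y}\|\le CM^{-\vartheta}$.*

*Proof.* We may assume that $M$ is large. Let $x_0$ be the orthogonal projection of $x$ onto the intersection of the hyperplanes $\alpha^\perp$ with $|\alpha(x)|\le M^{-1}$. There are only finitely many sets of roots, so $|x-x_0|\le C/M$. Hence $x_0\neq0$, and every root satisfies either $\alpha(x_0)=0$ or $|\alpha(x_0)|\ge M/2$. Define $y_0$ in the same way. Under the additional hypotheses, $(x_0,y_0)=(x,y)$.

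*Case 1: $(x_0,y_0)$ is critical.* By Lemma 4 and (H2), the set $S=H_R(x,y)$ lies in at most $|W|$ slabs of width $C/M$. So $I_S\le C/M$. Then (16) and Lemma 3 give $|\sigma_{x,y}|(S)\le C/M$.

*Case 2: $(x_0,y_0)$ is not critical.* Take $S=V$ in (16). By Lemma 3, the region where $d(x,x')>\sqrt M$ or $d(y,y')>\sqrt M$ contributes at most $CM^{-1/2}$.

In the remaining region, choose $u,v\in W$ with
$$|x'-ux_0|\le2\sqrt M,\qquad |y'-vy_0|\le2\sqrt M.$$
Let $z'\in\operatorname{supp}\nu^J_{x',y'}$. By (H1) and (H2), there is $z_0\in H_J(ux_0,vy_0)$ with $|z'-z_0|\le4\sqrt M$. For $3\sqrt M\le t\le M/4$ it follows that
$$q_t(x')\ge q_0(ux_0),\qquad q_t(y')\ge q_0(vy_0),\qquad q_{2t}(z')\le q_0(z_0).$$
Since $(x_0,y_0)$ is not critical, the triple $(x',y',z')$ has $\Delta_t\ge1$ throughout this range of $t$. Lemma 3 gives $\Lambda_J(x',y',z')\le CM^{-\kappa/2}$. Hence $\|\sigma_{x,y}\|\le CM^{-\vartheta}$. ∎

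### 5.4. Proof of (3) and of Theorem C

Let $(x,y)$ be a non-critical pair of nonzero vectors. By symmetry and dilation, we may assume $1=|x|\le|y|$. As in (11), we have $\nu_{x,y}=\sum_{j\ge0}\rho_j$ as distributions. Here $\rho_0=K_\zeta(x,y,z)\,dm(z)$, and for $j\ge1$ the measure $\rho_j$ is the image of $\sigma_{2^jx,2^jy}$ under $z\mapsto2^{-j}z$.

We have $K_\zeta(x,y,z)=L_\chi(y,z)$ with $J=R$ and $\chi=\zeta\,e(x,\cdot)$. Since $|x|=1$, (F1) shows that these functions $\chi$ form a bounded subset of $C_c^\infty(V)$. By (7), $\|\rho_0\|\le C$.

Let $\mathcal E$ be the set of nonzero numbers among the $|\alpha(x)|$ and $|\alpha(y)|$. It has at most $|R|$ elements. Put
$$M_j=\min_{a\in\mathcal E}\max\big(2^ja,(2^ja)^{-1}\big).$$
Then, with a constant independent of $x$ and $y$,
$$\sum_{j\ge1}M_j^{-\vartheta}\le\sum_{a\in\mathcal E}\sum_{j\in\mathbb Z}\min\big(2^ja,(2^ja)^{-1}\big)^\vartheta\le C.$$

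For all large $j$, the second part of Proposition 5 applies to $(2^jx,2^jy)$ with $M=M_j$. So $\sum_j\|\rho_j\|<\infty$, and $\nu_{x,y}$ is a finite, absolutely continuous measure. Together with Lemma 4, this proves Theorem C.

By (H1), this measure is carried by $S=H_R(x,y)$. Also $2^jS=H_R(2^jx,2^jy)$. The first part of Proposition 5 now gives the uniform bound
$$\|\nu_{x,y}\|=|\nu_{x,y}|(S)\le\|\rho_0\|+\sum_{j\ge1}|\rho_j|(S)\le C+C\sum_{j\ge1}M_j^{-\vartheta}\le A.$$

In particular, (3) holds for all regular $x$ and $y$. By the continuity of (2), it holds for all $x$ and $y$. This completes the induction. ∎

## 6. Consequences

**End of the proof of Theorem A.** By (F1) and (F2), $\tau_x$ is a contraction on $L^2(m)$ with adjoint $\tau_{-x}$. For Schwartz functions $f$ and $g$, (3) gives
$$\Big|\int\tau_xf\,\bar g\,dm\Big|=\Big|\int f\,\overline{\tau_{-x}g}\,dm\Big|\le A\|f\|_1\|g\|_\infty.$$
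Thus $\|\tau_x\|_{L^1\to L^1}\le A$. Interpolation gives the stated bound for $1\le p\le2$. Duality gives it for $2\le p\le\infty$, where on $L^\infty$ we define $\tau_x$ as the adjoint of $\tau_{-x}$.

Next,
$$f*g(y)=\int f(x)\,\tau_{-x}g(y)\,dm(x)=\int f(x)\,\tau_yg(-x)\,dm(x).$$
The first expression gives $\|f*g\|_q\le A\|f\|_1\|g\|_q$. The second gives $\|f*g\|_\infty\le A\|f\|_{q'}\|g\|_q$. Interpolating in $f$ yields Young's inequality. ∎

Transplantation also gives a pointwise estimate. For a fixed regular $\xi$, with a constant depending on $\xi$, it is due to Langen [L].

**Proposition 6.** *There is $C=C(R,k)$ such that, for all $x,\xi\in V$,*
$$|e(x,\xi)|\le C\sum_{w\in W}\prod_{\alpha\in R_+}\big(1+|\alpha(wx)\,\alpha(\xi)|\big)^{-k_\alpha}.$$

*Proof.* Call the sum $\Theta(x,\xi)$. We use induction on the rank, the case of rank zero being trivial. We may assume that $R$ spans $V$ and that $|\xi|=1$. One of the finitely many cutoffs $\chi_i$ of §3.3, taken with $N=1$, equals $1$ at $\xi$. With $J=J_i$, (4) and (7) give, for every $l$,
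$$|e(x,\xi)|\le C_l\int(1+d(x,x'))^{-l}\,\frac{|e_J(x',\xi)|}{P_{R\setminus J}(x')}\,dx'.$$
By the induction hypothesis and the $W_J$-invariance of $P_{R\setminus J}$, the fraction is at most
$$C\,\Theta(x',\xi)\le C'(1+d(x,x'))^\gamma\,\Theta(x,\xi).$$
Take $l>n+\gamma$. ∎

## 7. The compact analogue can fail

For the symmetric Jacobi polynomials of type $BC_1$ with nonnegative multiplicities, Gasper [G] proved a positive product formula. In rank two, even a signed one can fail to exist.

**Proposition 7.** *Consider $BC_2$ with multiplicity $k_1\in(0,1)$ on the short roots, $1$ on the middle roots and $k_2>0$ on the long roots. Normalize the symmetric Jacobi polynomials $\Phi$ to equal $1$ at the identity of the torus. Then there are points $s,t$ of the torus for which no finite measure $\nu$ satisfies $\Phi(s)\Phi(t)=\int\Phi\,d\nu$ for all $\Phi$. The same holds for the normalized non-symmetric Jacobi polynomials.*

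*Proof.* Put $a=k_1+k_2-\frac12$ and $b=k_2-\frac12$. The normalized one-variable Jacobi polynomials satisfy
$$p_l(x)={}_2F_1\big(-l,l+a+b+1;a+1;\tfrac{1-x}2\big)=p_l(-1)\,{}_2F_1\big(-l,l+a+b+1;b+1;\tfrac{1+x}2\big).$$
Let $U_1,U_2$ be independent $\mathrm{Beta}(b+1,k_1)$ random variables. Their moments are $(b+1)_j/(a+1)_j$. Comparing the two series gives
$$\mathbb E\,p_l\big((1-x)U_1-1\big)=p_l(-1)p_l(x).\tag{17}$$

In the cosine coordinates $x_1,x_2$, the orthogonality weight is $(x_1-x_2)^2$ times a product of Jacobi weights. So the symmetric polynomials are
$$\Phi(x_1,x_2)=c_{jl}\,\frac{p_j(x_1)p_l(x_2)-p_l(x_1)p_j(x_2)}{x_1-x_2},\qquad j>l\geq 0.$$
The linear terms of the two series give $\Phi(-1,-1)=-\frac{a+1}{b+1}p_j(-1)p_l(-1)$.

Apply (17) in both variables to $(x_1-x_2)\Phi$, and differentiate in $x_1$ at $(0,0)$. We obtain $\Phi(-1,-1)\Phi(0,0)=\mathcal L(\Phi)$, where
$$\mathcal L(f)=\frac{a+1}{b+1}\,\mathbb E\big[U_1\,\partial_1g(U_1-1,U_2-1)\big],\qquad g=(x_1-x_2)f.$$
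A product formula would therefore give $|\mathcal L(f)|\le C\|f\|_\infty$ for all symmetric polynomials $f$. By $C^1$ approximation, this would hold for all smooth symmetric $f$ on $[-1,1]^2$.

Take a smooth nondecreasing $h$ with $h=0$ on $(-\infty,-1]$ and $h=1$ on $[0,\infty)$. Take a nonzero bump function $u\ge0$ supported in $[-\frac34,-\frac14]$. For $0<\varepsilon<\frac18$, the functions
$$f_\varepsilon=\frac{h(x_1/\varepsilon)u(x_2)-u(x_1)h(x_2/\varepsilon)}{x_1-x_2}$$
are smooth, symmetric and uniformly bounded. The density of $U_1$ is at least $c\varepsilon^{k_1-1}$ on $[1-\varepsilon,1)$. Hence $\mathcal L(f_\varepsilon)\ge c'\varepsilon^{k_1-1}-C\to\infty$ as $\varepsilon\to0$, a contradiction.

Finally, each $\Phi$ is the $W$-average of every normalized non-symmetric polynomial whose label lies in the corresponding orbit. It is also a linear combination of those polynomials [O], with coefficients summing to one. So a non-symmetric product formula, averaged over $W\times W$, would give a symmetric one. ∎
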